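\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{parag}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Ox}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
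\newcommand{\fq}{\mathfrak{q}}
\newcommand{\op}{\operatorname}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\dra}{\dashrightarrow}

\title{Non-Uniruledness of Hilbert Modular Varieties\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In positive characteristic, a variety of general type can be unirational. The classification of complex Hilbert modular varieties therefore does not tell us whether their reductions are covered by rational curves. Let $F$ be a totally real field of degree $g\ge 2$ and discriminant $D.$ We prove that, if $D^{1/g}$ exceeds an absolute constant, then the level one Hilbert modular varieties of $F$ are not uniruled, even inseparably, in any characteristic $p\nmid D.$ For real quadratic fields, $D\ge 2\cdot 10^7$ suffices. If $p$ is inert in $F,$ we also prove that the rational and elliptic curves lie in a proper closed subset. Using the $p$-curvature of the Gauss--Manin connection, we descend any generically ordinary curve along partial Frobenius morphisms until its Kodaira--Spencer map is nondegenerate. We then bound its height by means of a modular form whose zeros absorb the ramification, tame or wild, at the cusps and at the elliptic points.
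\end{abstract}

\tableofcontents

\section{Introduction}

\begin{parag}
The goal of this article is to determine whether Hilbert modular varieties of large discriminant can become uniruled after reduction modulo a prime. Over $\C,$ the Hilbert modular surfaces were classified by Hirzebruch, Van de Ven and Zagier (\cite{HV}, \cite{HZ}), and all but finitely many of them are of general type. Tsuyumine extended this last statement to higher dimensions (\cite{Tsuyumine}). In characteristic zero, this excludes the existence of a covering family of rational curves. In characteristic $p$ it does not, since an inseparable covering family kills all pluricanonical forms. For instance, the Fermat surface of degree $p+1$ is unirational (\cite{Shioda}), and so is every supersingular K3 surface of Artin invariant at most $9$ (\cite{Zou}). For a given field and a given prime, one can try to exclude uniruledness by computing the slopes of Frobenius from Hecke eigenvalues. Such a computation has to be redone for each $p.$ To our knowledge, no level one Hilbert modular variety was known to be non-uniruled at all primes of good reduction. We prove that this holds as soon as the root discriminant is large.
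\end{parag}

\begin{parag}
Let $F$ be a totally real number field of degree $g\ge 2,$ with ring of integers $\Ox$ and discriminant $D.$ Let $k$ be an algebraically closed field of characteristic $p>0$ not dividing $D.$ For a fractional ideal $\fc,$ we denote by $Y_{\fc}$ the coarse moduli space over $k$ of $\fc$-polarized abelian varieties with real multiplication by $\Ox,$ without level structure \eqref{moduli}. Our main result is the following.
\end{parag}

\begin{theorem}[\ref{main}]
There exists an effectively computable absolute constant $c$ with the following property. Suppose that $D\ge c^g,$ or that $g=2$ and $D\ge 2\cdot 10^7.$ Then, for every prime $p\nmid D$ and every $\fc$:
\begin{enumerate}
\item The variety $Y_{\fc}$ is not uniruled. In particular, it is not unirational.
\item If $p$ is inert in $F,$ the curves of geometric genus $0$ or $1$ of $Y_{\fc}$ are contained in a proper closed subset.
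\end{enumerate}
\end{theorem}

In each degree $g\ge 2,$ only finitely many fields thus have a Hilbert modular variety that is uniruled at some prime not dividing the discriminant. The primes $2$ and $3$ are allowed. The second assertion fails for split primes \eqref{split}. We do not treat the primes dividing $D,$ nor infinite sequences of fields of bounded root discriminant.

\begin{parag}
Let us describe the steps of the proof. A rational map $\varphi$ from a curve $C$ to $Y_{\fc}$ has a Kodaira--Spencer map with $g$ components $\theta_{\tau},$ indexed by the homomorphisms $\tau:\Ox\ra k.$ We say that $\varphi$ is \emph{nondegenerate} if none of them vanishes. In characteristic $p,$ this can fail even if $\varphi$ is birational onto its image. In section \ref{secdescent}, we show that, on the ordinary locus, the partial Frobenius morphisms $\Fr_{\fp},$ for $\fp\mid p,$ account for every such failure.
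\end{parag}

\begin{proposition}[\ref{descent}]
Every nonconstant rational map $C\dra Y_{\fc}$ whose image meets the ordinary locus is the composition of a nondegenerate map $C\dra Y_{\fc'}$ with finitely many partial Frobenius morphisms.
\end{proposition}

\begin{parag}
The height $h(\varphi)$ of a nondegenerate map is bounded in terms of the genus of $C$ and of local contributions from the cusps and the elliptic points. For $p\in\{2,3\},$ the latter involve wild ramification. In section \ref{secfixed}, we prove that the fixed schemes of elliptic automorphisms are flat over the Witt vectors. This allows us to control the wild contributions by vanishing conditions imposed in characteristic zero, whose number is bounded independently of $p.$ In section \ref{secforms}, we construct a modular form satisfying all the necessary conditions, under the assumption
\begin{itemize}
\item[$(H_{\mu})$] \hfil $\displaystyle \frac{2D^{3/2}\zeta_F(2)}{(4\pi^2)^g}>\kappa D\left(\frac{\mu}{g}\right)^g+\varepsilon\,\frac{(11\mu)^g}{g!}.$
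\end{itemize}
Here $\mu>g/2$ is a rational number, $\kappa$ is the residue of $\zeta_F$ at $1$ and $\varepsilon$ counts elliptic conjugacy classes \eqref{moduli}. We deduce the following inequality in section \ref{secheight}, and we check $(H_{\mu})$ in section \ref{secnum}.
\end{parag}

\begin{theorem}[\ref{height}]
Suppose that $(H_{\mu})$ holds. There exists a proper closed subset $Z_{\fc}\subset Y_{\fc}$ such that, for every curve $C$ of genus $g_C$ and every nondegenerate map $\varphi:C\dra Y_{\fc}$ whose image is not contained in $Z_{\fc},$
$$0<h(\varphi)\le \frac{g\mu}{2\mu-g}\,(2g_C-2).$$
\end{theorem}

\begin{parag}
The closest earlier work is that of Rousseau and Touzet (\cite{RT}), who proved the Green--Griffiths--Lang conjecture for complex Hilbert modular varieties, up to finitely many exceptions. They also use modular forms with zeros of high order at the cusps and at the elliptic points, and the method of counting such forms goes back to Tai and Tsuyumine (\cite{Tai}, \cite{Tsuyumine}). Removing a power of Frobenius in order to use the Kodaira--Spencer map is Szpiro's method for elliptic curves (\cite{Szpiro}). The relation between the tautological foliations of $Y_{\fc}$ and the partial Frobenius morphisms was studied by Goren and de Shalit (\cite{GdS}); lemmas \ref{allornone} and \ref{onestep} are versions for curves of this relation. Finally, an Arakelov inequality for abelian schemes that lift modulo $p^2$ is proved in \cite{Cheng}. It is not available here, since the members of a covering family need not lift.
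\end{parag}

\section{Notations and conventions}

\begin{parag}
Throughout, $F$ is a totally real number field of degree $g\ge 2.$ We denote by $\Ox,$ $D,$ $h_F$ and $R_F$ its ring of integers, discriminant, class number and regulator, and by $\Nm$ and $\Tr$ the norm and the trace to $\Q.$ The residue of $\zeta_F$ at $1$ is
$$\kappa=2^{g-1}h_FR_F/\sqrt{D}.$$
For a fractional ideal $\fn,$ we denote by $\fn^{\vee}$ its dual for the trace form.
\end{parag}

\begin{parag}
We fix a prime $p\nmid D$ and an algebraically closed field $k$ containing $\Fpb.$ We denote by $W$ the ring of Witt vectors of $\Fpb$ and we fix an embedding $W\subset \C.$ For $e$ prime to $p,$ the root of unity $\zeta_e=\exp(2\pi i/e)$ then belongs to $W.$ The set $\Sigma$ of ring homomorphisms $\Ox\ra \Fpb$ has $g$ elements. It is the disjoint union of subsets $\Sigma_{\fp},$ indexed by the primes $\fp\mid p,$ which are the orbits of Frobenius.

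The letter $C$ denotes a smooth projective connected curve over $k$ and $g_C$ its genus. A variety $Y$ is \emph{uniruled} if there is a dominant rational map $\mathbb{P}^1\times B\dra Y$ with $\dim B=\dim Y-1.$ This map is not required to be separable.
\end{parag}

\section{Preliminaries}

\begin{parag}\label{moduli}
The facts recalled in \ref{moduli}--\ref{forms} on integral models can be found in \cite{Rapoport}, \cite{Chai} and (\cite{Katz78} \S 1). Let $\fc$ be a fractional ideal. Consider the stack over $\Z[1/D]$ of $\fc$-polarized abelian schemes $A\ra S$ of relative dimension $g$ with an action of $\Ox$ such that $\op{Lie}A$ is an invertible $\Ox\otimes\Ox_S$-module. We denote by $Y_{\fc}$ the coarse space of its fiber over $k.$ It is a variety of dimension $g,$ defined over $\Fp,$ in which the ordinary locus is open and dense. Multiplication by a totally positive $a\in F$ identifies $Y_{\fc}$ with $Y_{a\fc}.$

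The complex fiber is the quotient of the product of $g$ upper half planes by a group $\Gamma=\op{SL}(\Ox\oplus\fb),$ where the ideal $\fb$ depends on $\fc.$ We denote by $\varepsilon$ the maximum, over all $\fc,$ of the number of conjugacy classes of nontrivial elements of finite order of $\Gamma/\{\pm1\}.$
\end{parag}

\begin{parag}\label{level}
Fix a prime $n\ge 5$ not dividing $pD.$ Adding a full level $n$ structure with prescribed Weil pairing, we obtain a smooth $W$-scheme $M$ with geometrically irreducible fibers. The finite group $H=\Gamma/\{\pm1\}\Gamma(n)$ acts on $M$ and $Y_{\fc}=M_k/H.$ The stabilizer of a geometric point is $\op{Aut}(A)/\{\pm1\},$ where $\op{Aut}(A)$ is the group of $\Ox$-linear automorphisms respecting the polarization.

Let $\ov{M}$ be a smooth $H$-equivariant toroidal compactification of $M,$ with boundary $\partial.$ The Hodge bundle on $\ov{M}$ is a direct sum of line bundles $\omega_{\tau},$ for $\tau\in\Sigma.$ We set $\omega=\bigotimes_{\tau}\omega_{\tau}.$ This line bundle is the pullback of an ample line bundle on the minimal compactification. The Kodaira--Spencer map gives an isomorphism
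\begin{equation}\label{KS}
\bigoplus_{\tau\in\Sigma}\omega_{\tau}^{2}\xrightarrow{\sim}\Omega^1_{\ov{M}/W}(\log\partial).
\end{equation}
\end{parag}

\begin{parag}\label{cusps}
The group $\Gamma$ has $h_F$ cusps. The stabilizer of a cusp is $\fn\rtimes\Ox^{\times},$ for a fractional ideal $\fn.$ The completion of $\ov{M}$ along a connected component of $\partial$ above this cusp is the quotient of a formal torus embedding by the free action of the squares of the units congruent to $1$ modulo $n.$ The characters of the torus are denoted by $q^{\nu},$ for $\nu\in n^{-1}\fn^{\vee},$ and the cones consist of $0$ and of totally positive vectors. A unit $u$ acts by $q^{\nu}\mapsto q^{u^2\nu}$ and an element $b\in\fn$ acts by $q^{\nu}\mapsto\exp(2\pi i\Tr(b\nu))q^{\nu}.$
\end{parag}

\begin{parag}\label{forms}
Let $w$ be a positive even integer. The $W$-module $\Gamma(\ov{M},\omega^w)^H$ is free of finite rank, and its extension to $\C$ is the space of modular forms of parallel weight $w$ for $\Gamma.$ By the dimension formula (\cite{Shimizu}, see also \cite{Freitag} II), its rank is asymptotic, as $w\ra\infty,$ to
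\begin{equation}\label{dim}
2^{1-g}|\zeta_F(-1)|\,w^g=\frac{2D^{3/2}\zeta_F(2)}{(4\pi^2)^g}\,w^g.
\end{equation}
At each cusp, an element $f$ of this module has an expansion $\sum a(\nu)q^{\nu}$ with respect to a generator of $\omega^w.$ Here $\nu$ runs over $0$ and the totally positive elements of $\fn^{\vee},$ and $a(u^2\nu)=a(\nu)\in W$ for all $u\in\Ox^{\times}.$
\end{parag}

\begin{parag}\label{partial}
For $\fp\mid p,$ dividing $A$ by the intersection of $A[\fp]$ with the kernel of the relative Frobenius defines the \emph{partial Frobenius morphism} (\cite{TX}, \cite{Diamond})
$$\Fr_{\fp}:Y_{\fc}\ra Y_{\fc\fp}.$$
These morphisms are defined over $\Fp$ and commute with each other. Under the identification of $Y_{p\fc}$ with $Y_{\fc},$ their composition over all $\fp\mid p$ is the $k$-linear Frobenius endomorphism $\Fr$ of $Y_{\fc}.$ In particular, they are finite. If $B$ is the image of $A$ by $\Fr_{\fp},$ then the isogenies $A\ra B\ra A^{(p)}$ induce isomorphisms
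$$B[\fp^{\infty}]\xrightarrow{\sim}A^{(p)}[\fp^{\infty}],\qquad A[\fq^{\infty}]\xrightarrow{\sim}B[\fq^{\infty}]\quad(\fq\mid p,\ \fq\ne\fp),$$
and hence horizontal filtered isomorphisms on the corresponding components of $H^1_{\mathrm{dR}}.$
\end{parag}

\section{The fixed schemes}\label{secfixed}

\begin{lemma}\label{aut}
Let $A$ be the abelian variety corresponding to a geometric point of $M.$
\begin{enumerate}
\item The group $\op{Aut}(A)/\{\pm1\}$ is isomorphic to a finite subgroup of $\op{PGL}_2(\C).$
\item Let $\gamma\in\op{Aut}(A)$ be of order $e>1$ modulo $\pm1.$ Then $F[\gamma]$ is a totally imaginary quadratic extension of $F$ and $\Ox[\gamma]\otimes W$ is a product of discrete valuation rings. If $p$ divides $e,$ then $e=p$ and $p\in\{2,3\}.$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\ne p$ be a prime. Any $\gamma\in\op{Aut}(A)$ has finite order and acts with determinant $1$ on the rational Tate module, which is free of rank $2$ over $F\otimes\Q_{\ell}.$ So $t=\gamma+\gamma^{-1}$ lies in the intersection of $\op{End}(A)\otimes\Q$ and $F\otimes\Q_{\ell},$ which is $F.$ If $t=\pm2,$ then $\gamma=\pm1.$ It follows that $\op{Aut}(A)$ embeds in $\op{SL}_2(F_{\lambda})$ for any place $\lambda\mid\ell,$ which gives the first assertion.

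If $\gamma\ne\pm1,$ then $4-t^2$ is totally positive, so $F[\gamma]$ is a totally imaginary quadratic extension of $F.$ The group generated by $\gamma$ and $-1$ is cyclic of order $2e,$ so $F$ contains the maximal real subfield of the field of $2e$-th roots of unity. This subfield is then unramified at $p.$ If $p\mid e,$ this forces $2e\in\{4,6\}.$ In that case, $\Ox[\gamma]\otimes W$ is a product of copies of $W[\sqrt{-1}]$ if $p=2,$ and of $W[\sqrt{-3}]$ if $p=3.$ If $p\nmid e,$ one of $\pm\gamma$ has order prime to $p$ and $\Ox[\gamma]\otimes W$ is a product of copies of $W.$
\end{proof}

\begin{proposition}\label{fixed}
Let $\sigma\ne1$ be an element of $H,$ $M^{\sigma}\subset M$ its fixed scheme and $\calI_{\sigma}$ the ideal of $M^{\sigma}.$
\begin{enumerate}
\item Both fibers of $M^{\sigma}$ over $W$ are finite and the generic one is reduced.
\item For every $r\ge1,$ the sheaf $\Ox_M/\calI_{\sigma}^r$ is flat over $W.$
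\end{enumerate}
\end{proposition}

\begin{proof}
In characteristic zero, the fixed scheme of an automorphism of finite order of a smooth variety is smooth, and elliptic points are isolated. This proves the assertion on the generic fiber.

Suppose that the special fiber contains an integral curve, with function field $K.$ The corresponding abelian variety $A$ over $K$ has an automorphism $\gamma\ne\pm1.$ Its Kodaira--Spencer map is nonzero by \eqref{KS}. The Dieudonn\'e module of $A_{\ov{K}}$ is torsion free over $\Ox[\gamma]\otimes W(\ov{K}),$ which is a product of discrete valuation rings by \ref{aut}. It has rank one over each factor, since $F[\gamma]$ is a field of degree $2g.$ So $H^1_{\mathrm{dR}}(A/K)$ is free of rank one over $\Ox[\gamma]\otimes K.$

Now $\Ox[\gamma]\otimes\Fpb$ is a product of rings of the form $\Fpb[x]/(x^j),$ so every ideal of $\Ox[\gamma]\otimes K$ is generated by an ideal of $\Ox[\gamma]\otimes\Fpb.$ The Hodge filtration is therefore equal to $\fa H^1_{\mathrm{dR}}(A/K)$ for such an ideal $\fa.$ Since $\Ox[\gamma]\otimes\Fpb$ acts by horizontal endomorphisms, the Hodge filtration is horizontal. This is a contradiction, and the first assertion follows.

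Let $x$ be a point of the special fiber of $M^{\sigma}.$ As $M^{\sigma}$ is a pullback of the diagonal of $M\times_WM,$ the ideal $\calI_{\sigma,x}$ has $g$ generators. Together with $p,$ they form a system of parameters of the regular local ring $\Ox_{M,x},$ hence a regular sequence. So $\Ox_{M,x}/\calI_{\sigma,x}$ has no $p$-torsion, and each $\calI_{\sigma,x}^j/\calI_{\sigma,x}^{j+1}$ is free over it. This proves the second assertion.
\end{proof}

\section{Descent along the partial Frobenius morphisms}\label{secdescent}

\begin{parag}\label{curves}
Let $\varphi:C\dra Y_{\fc}$ be a nonconstant rational map. By \ref{fixed}, the morphism $M_k\ra Y_{\fc}$ is an $H$-torsor away from finitely many points. Choosing a connected component of its pullback to the generic point of $C,$ we obtain a Galois covering of curves $\wt{C}\ra C,$ with group $G\subset H,$ and a $G$-equivariant morphism
$$\wt{\varphi}:\wt{C}\ra\ov{M}_k.$$
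Let $S\subset\wt{C}$ be the reduced inverse image of $\partial.$ By \eqref{KS}, the differential of $\wt{\varphi}$ has components
\begin{equation}\label{theta}
\theta_{\tau}:\wt{\varphi}^*\omega_{\tau}^2\ra\Omega^1_{\wt{C}}(S),\qquad\tau\in\Sigma.
\end{equation}
They all vanish if and only if $d\varphi=0.$

Let $A$ be the abelian variety over $k(\wt{C})$ defined by $\wt{\varphi}$ and let $\calH_{\tau}$ be the $\tau$-component of $H^1_{\mathrm{dR}}(A).$ Then $\theta_{\tau}=0$ if and only if the Hodge line $\omega_{\tau}\subset\calH_{\tau}$ is horizontal for the Gauss--Manin connection.
\end{parag}

\begin{definition}
The \emph{height} of $\varphi$ is the number $h(\varphi)=\deg(\wt{\varphi}^*\omega)/|G|,$ which is positive by \ref{level}. We say that $\varphi$ is \emph{ordinary} if $A$ is ordinary, and \emph{nondegenerate} if $\theta_{\tau}\ne0$ for all $\tau\in\Sigma.$ Both terms will only be applied to nonconstant maps.
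\end{definition}

\begin{lemma}\label{allornone}
Suppose that $\varphi$ is ordinary and let $\fp\mid p.$ If $\theta_{\tau}=0$ for one $\tau\in\Sigma_{\fp},$ then $\theta_{\tau}=0$ for all $\tau\in\Sigma_{\fp}.$
\end{lemma}

\begin{proof}
Let $\tau'\in\Sigma_{\fp}$ be defined by $\tau'(a)^p=\tau(a).$ The conjugate filtration and the Cartier isomorphism give an exact sequence
$$0\ra(\calH_{\tau'}/\omega_{\tau'})^{(p)}\ra\calH_{\tau}\ra\omega_{\tau'}^{(p)}\ra0.$$
By (\cite{Katz72} 3.2), the $p$-curvature of $\calH_{\tau}$ kills the left term and has its image in it, and the induced map from the right term to the left term is, up to sign, the Frobenius pullback of the Kodaira--Spencer map of $\calH_{\tau'}.$

Since $A$ is ordinary, the line $\omega_{\tau}$ is a complement to the left term. If $\theta_{\tau}=0,$ this line is horizontal, hence stable under the $p$-curvature, hence killed by it. The $p$-curvature is then zero, and so $\theta_{\tau'}=0.$ We conclude because $\Sigma_{\fp}$ is a single Frobenius orbit.
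\end{proof}

\begin{lemma}\label{onestep}
If $\theta_{\tau}=0$ for all $\tau\in\Sigma_{\fp},$ then there exists $\varphi':C\dra Y_{\fc\fp^{-1}}$ such that $\varphi=\Fr_{\fp}\circ\varphi'.$
\end{lemma}

\begin{proof}
Let $\Psi:Y_{\fc}\ra Y_{p\fc\fp^{-1}}=Y_{\fc\fp^{-1}}$ be the composition of the $\Fr_{\fq}$ for $\fq\ne\fp,$ so that $\Fr_{\fp}\circ\Psi=\Fr.$ Let $B$ be the image of $A$ by $\Psi.$ By \ref{partial}, the components of $H^1_{\mathrm{dR}}(B)$ indexed by $\Sigma_{\fp}$ are those of $A,$ and the other ones are those of $A^{(p)}.$ The Hodge filtration is horizontal on all of them, so $d(\Psi\circ\varphi)=0.$

An element of $k(C)$ with zero differential is a $p$-th power. Hence $\Psi\circ\varphi=\Fr\circ\varphi'$ for some $\varphi':C\dra Y_{\fc\fp^{-1}}.$ Applying $\Fr_{\fp},$ we get
$$\Fr\circ\varphi=\Fr_{\fp}\circ\Fr\circ\varphi'=\Fr\circ\Fr_{\fp}\circ\varphi'.$$
The result follows since $\Fr$ is injective on points with values in a field.
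\end{proof}

\begin{lemma}\label{terminates}
Suppose that $\varphi$ is ordinary and let $\fp\mid p.$ There exists $j\ge1$ such that $\varphi$ does not factor through $\Fr_{\fp}^j.$
\end{lemma}

\begin{proof}
Suppose that $\varphi=\Fr_{\fp}^j\circ\varphi_j$ for every $j.$ We first reduce to the case $k=\Fpb.$ By spreading out, there is a valuation ring of $k,$ containing $\Fpb$ and with residue field $\Fpb,$ over which $C$ has a smooth model and $\varphi$ has a nonconstant ordinary reduction. The local ring of this model at the generic point of its special fiber is a valuation ring of $k(C),$ and $\varphi$ is a point with values in it. So is $\varphi_j,$ because $\Fr_{\fp}^j$ is finite. We may thus replace $\varphi$ and the $\varphi_j$ with their reductions.

Now $A$ is defined over a global function field $K.$ Over a separable closure $K^s,$ it is the image by $\Fr_{\fp}^j$ of an ordinary abelian variety $A_j,$ so that $A[\fp^j]\simeq A_j[\fp^j]^{(p^j)}.$ The kernel of the iterated Frobenius $A_j[\fp^j]\ra A_j[\fp^j]^{(p^j)}$ is the connected part. Its image is therefore an \'etale subgroup which splits the connected-\'etale sequence of $A[\fp^j].$ Over a field, such a splitting is unique. These splittings are thus compatible and defined over $K.$ We obtain an $\Ox$-linear idempotent of $A[p^{\infty}]$ which does not belong to $\Ox\otimes\Z_p.$

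By de Jong's theorem (\cite{deJong} 2.6), $\op{End}(A)\otimes\Z_p=\op{End}(A[p^{\infty}]).$ The centralizer of $F$ in $\op{End}(A)\otimes\Q$ is then a semisimple algebra strictly larger than $F,$ so it contains a commutative semisimple subalgebra of dimension $2g.$ By a theorem of Grothendieck (\cite{Oort}), there is an isogeny $B_{\ov{K}}\ra A_{\ov{K}}$ with $B$ defined over $\Fpb.$ Since $B$ is ordinary, every finite subgroup scheme of $B_{\ov{K}}$ is defined over $\Fpb.$ So $A_{\ov{K}}$ is defined over $\Fpb,$ and then so are its endomorphisms and its polarization. This contradicts the fact that $\varphi$ is nonconstant.
\end{proof}

\begin{proposition}\label{descent}
Let $\varphi:C\dra Y_{\fc}$ be an ordinary map. There exist a fractional ideal $\fc',$ a nondegenerate map $\varphi_0:C\dra Y_{\fc'}$ and a composition $\Phi:Y_{\fc'}\ra Y_{\fc}$ of partial Frobenius morphisms, possibly empty, such that $\varphi=\Phi\circ\varphi_0.$
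\end{proposition}

\begin{proof}
If some $\theta_{\tau}$ vanishes, then $\varphi=\Fr_{\fp}\circ\varphi'$ for some $\fp,$ by \ref{allornone} and \ref{onestep}. The map $\varphi'$ is again ordinary and we repeat the argument. If the process did not stop, some prime $\fp$ would occur infinitely often. As the partial Frobenius morphisms commute, this would contradict \ref{terminates}.
\end{proof}

\section{Modular forms with prescribed zeros}\label{secforms}

\begin{parag}\label{coordinates}
Let $\sigma\in H$ be of order $e>3$ and let $x\in M^{\sigma}(\Fpb).$ By \ref{aut}, $e$ is prime to $p.$ So $M^{\sigma}$ is smooth over $W,$ hence \'etale by \ref{fixed}, and $x$ lifts to a unique $W$-point of $M^{\sigma}.$ We can choose formal coordinates $z_1,\ldots,z_g$ along this point such that
$$\sigma^*z_i=\zeta_e^{a_i}z_i,\qquad 0<a_i<e.$$
We make such a choice for one pair $(\sigma,x)$ in each $H$-orbit.

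The corresponding complex point is the fixed point of an elliptic element of $\Gamma,$ of trace $t\in\Ox.$ Its rotation factors are the $\zeta_e^{a_i},$ so the numbers $|1-\zeta_e^{a_i}|^2$ are the conjugates of $4-t^2.$ Since $|1-\zeta_e^{a_i}|\le2\pi a_i/e$ and $\Nm(4-t^2)\ge1,$ we get
\begin{equation}\label{prod}
a_1\cdots a_g\ge\left(\frac{e}{2\pi}\right)^g.
\end{equation}
\end{parag}

\begin{definition}\label{admissible}
Let $m$ be a positive integer. We say that $f\in\Gamma(\ov{M},\omega^w)^H$ is \emph{$m$-admissible} if it satisfies the following conditions:
\begin{itemize}
\item[(a)] At each cusp, $a(\nu)=0$ whenever $\Nm(\nu)\Nm(\fn)<(m/g)^g.$
\item[(b)] For every $\sigma\in H$ of order $2$ or $3,$ $f$ vanishes to order at least $11m$ at each point of the generic fiber of $M^{\sigma}.$
\item[(c)] For each pair $(\sigma,x)$ chosen in \ref{coordinates}, $f$ belongs, in a local trivialization of $\omega^w,$ to the ideal generated by the monomials $z_1^{\alpha_1}\cdots z_g^{\alpha_g}$ such that $\sum a_i\alpha_i\ge me.$
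\end{itemize}
\end{definition}

\begin{proposition}\label{existence}
Let $\mu$ be a positive rational number such that $(H_{\mu})$ holds. There exist a positive even integer $w$ such that $m=\mu w$ is an integer, and an $m$-admissible form $f\in\Gamma(\ov{M},\omega^w)^H$ whose restriction to $M_k$ is nonzero.
\end{proposition}

\begin{proof}
We count the linear conditions in \ref{admissible} as $w\ra\infty.$

The totally positive vectors of $F\otimes\mathbb{R}$ of norm at most $X,$ modulo the squares of the units, form a domain of volume $2^{g-1}R_FX.$ The lattice $\fn^{\vee}$ has covolume $(\Nm(\fn)\sqrt{D})^{-1}.$ So the number of conditions in (a), over all the cusps, is asymptotic to
$$h_F\,2^{g-1}R_F\sqrt{D}\,(m/g)^g=\kappa D\,(m/g)^g.$$

The $H$-orbits of pairs $(\sigma,x),$ with $\sigma\ne1$ and $x\in M^{\sigma}(\C),$ correspond to the conjugacy classes of nontrivial elements of finite order of $\Gamma/\{\pm1\}.$ There are at most $\varepsilon$ of them. The orbits considered in (c) inject into this set by \ref{coordinates}. As $f$ is $H$-invariant, each orbit in (b) imposes at most $(1+o(1))(11m)^g/g!$ conditions. Each orbit in (c) imposes at most
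$$(1+o(1))\frac{(me)^g}{g!\,a_1\cdots a_g}\le(1+o(1))\frac{(2\pi m)^g}{g!}$$
conditions, by \eqref{prod}, and $2\pi<11.$

By \eqref{dim} and $(H_{\mu}),$ there is a nonzero $m$-admissible form for $w$ large and sufficiently divisible. Admissibility is preserved under division by $p.$ After dividing by the largest possible power of $p,$ the form is nonzero on the special fiber.
\end{proof}

\section{The height inequality}\label{secheight}

\begin{parag}\label{ry}
Keep the notation of \ref{curves}. For a closed point $y$ of $\wt{C},$ let $I_y\subset G$ be its inertia group and $d_y$ the exponent of the different of $\wt{C}\ra C$ at $y.$ We set $r_y=d_y+1$ if $y\in S$ and $r_y=d_y$ otherwise. The Riemann--Hurwitz formula reads
\begin{equation}\label{RH}
\deg\Omega^1_{\wt{C}}(S)=|G|(2g_C-2)+\sum_yr_y.
\end{equation}
\end{parag}

\begin{lemma}\label{inertia}
Suppose that $y\notin S.$ Then either $I_y$ is cyclic of order $e>3$ prime to $p,$ or $|I_y|\le12$ and every element of $I_y$ has order at most $3.$
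\end{lemma}

\begin{proof}
If $p$ does not divide $|I_y|,$ then $I_y$ is cyclic and the assertion is clear. Otherwise, $I_y$ has a nontrivial normal Sylow $p$-subgroup. It fixes $\wt{\varphi}(y),$ so, by \ref{aut}, it is cyclic, dihedral or isomorphic to one of $A_4,$ $S_4$ and $A_5.$ By the same lemma, $p\in\{2,3\}$ and every element of order divisible by $p$ has order $p.$

The groups $S_4$ and $A_5$ have no nontrivial normal Sylow subgroup. If $I_y$ is cyclic, it has order $p.$ If it is dihedral and $p=3,$ it has order $6.$ If it is dihedral and $p=2,$ its normal Sylow $2$-subgroup contains all the reflections. So $I_y$ is a $2$-group without elements of order $4,$ and it has order at most $4.$ These groups and $A_4$ satisfy the second alternative.
\end{proof}

\begin{proposition}\label{local}
Let $f$ be an $m$-admissible form. For every closed point $y$ of $\wt{C},$
$$\ord_y(\wt{\varphi}^*f)\ge mr_y.$$
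\end{proposition}

\begin{proof}
Suppose first that $y\in S.$ We lift the restriction of $\wt{\varphi}$ to the formal neighborhood of $y$ to the torus embedding of \ref{cusps}. There is a totally positive $\beta\in F$ such that $\ord_y(q^{\nu})=\Tr(\beta\nu)$ for all $\nu.$ An element $\sigma\in I_y$ stabilizes the component of $\partial$ containing $\wt{\varphi}(y).$ It is hence represented by an element $(b,u)\in\fn\rtimes\Ox^{\times},$ which we can choose so that its action is compatible with our lifting. Since $\sigma$ preserves $\ord_y,$ we have $u^2\beta=\beta,$ so $u=\pm1.$

It follows that $I_y$ is contained in the image of $\fn/n\fn.$ Its order $e$ is then prime to $p,$ and $r_y=e.$ It also follows that $q^{\nu}$ is invariant under $I_y$ for $\nu\in\fn^{\vee},$ so that $\beta/e\in\fn$ and $\Nm(\beta)\ge e^g\Nm(\fn).$ If $a(\nu)\ne0,$ condition (a) and the inequality of arithmetic and geometric means give
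$$\ord_y(q^{\nu})=\Tr(\beta\nu)\ge g\,\Nm(\beta\nu)^{1/g}\ge me.$$
This proves the result in this case.

Suppose now that $y\notin S$ and that $I_y$ is nontrivial. Let $\varpi$ be a uniformizer at $y.$ We consider the two alternatives of \ref{inertia}.

In the first one, $r_y=e-1.$ Let $\sigma$ be the generator of $I_y$ such that $\sigma^*\varpi\equiv\zeta_e\varpi$ modulo $\varpi^2.$ Translating $\wt{\varphi}$ by an element of $H,$ we may suppose that $(\sigma,\wt{\varphi}(y))$ is one of the pairs chosen in \ref{coordinates}. Then $\wt{\varphi}^*z_i$ is zero or has a positive order congruent to $a_i$ modulo $e.$ So $\ord_y(\wt{\varphi}^*z_i)\ge a_i,$ and condition (c) gives $\ord_y(\wt{\varphi}^*f)\ge me.$

In the second one, set $i(\sigma)=\ord_y(\sigma^*\varpi-\varpi)$ for $\sigma\in I_y\setminus\{1\}.$ Hilbert's formula gives $r_y=\sum_{\sigma\ne1}i(\sigma).$ This sum has at most $11$ terms, so $11\,i(\sigma)\ge r_y$ for some $\sigma,$ which has order $2$ or $3.$ By condition (b) and \ref{fixed} (1), the image of $f$ in $\omega^w/\calI_{\sigma}^{11m}\omega^w$ vanishes on the generic fiber. By \ref{fixed} (2), it is zero.

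The ideal $\calI_{\sigma}$ is generated at $\wt{\varphi}(y)$ by the functions $\sigma^*s-s.$ For every $s'\in k[[\varpi]],$ the element $\sigma^*s'-s'$ is divisible by $\sigma^*\varpi-\varpi.$ By the equivariance of $\wt{\varphi},$ we deduce that
$$\ord_y(\wt{\varphi}^*f)\ge11m\,i(\sigma)\ge mr_y.\qedhere$$
\end{proof}

\begin{theorem}\label{height}
Let $\mu>g/2$ be a rational number such that $(H_{\mu})$ holds. For every $\fc,$ there exists a proper closed subset $Z_{\fc}\subset Y_{\fc},$ defined over a finite field, such that every nondegenerate map $\varphi:C\dra Y_{\fc}$ whose image is not contained in $Z_{\fc}$ satisfies
$$0<h(\varphi)\le\frac{g\mu}{2\mu-g}\,(2g_C-2).$$
In particular, $g_C\ge2.$
\end{theorem}

\begin{proof}
Let $w,$ $m$ and $f$ be as in \ref{existence} and let $Z_{\fc}$ be the image of the zero locus of $f$ in $M_k.$ It is a proper closed subset, since $M_k$ is irreducible. The section $\wt{\varphi}^*f$ of $\wt{\varphi}^*\omega^w$ is nonzero, so \ref{local} gives
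$$w\deg\wt{\varphi}^*\omega\ge m\sum_yr_y.$$
On the other hand, the $g$ morphisms \eqref{theta} are nonzero. Adding the resulting inequalities of degrees and using \eqref{RH}, we get
$$2\deg\wt{\varphi}^*\omega\le g|G|(2g_C-2)+g\sum_yr_y\le g|G|(2g_C-2)+\frac{g}{\mu}\deg\wt{\varphi}^*\omega.$$
The result follows on dividing by $|G|.$
\end{proof}

\begin{corollary}\label{smallgenus}
Suppose that $(H_{\mu})$ holds for some rational number $\mu>g/2.$ Then the curves of geometric genus at most $1$ of $Y_{\fc}$ are contained in a countable union of proper closed subsets, and $Y_{\fc}$ is not uniruled. If $p$ is inert in $F,$ these curves are contained in a single proper closed subset.
\end{corollary}

\begin{proof}
Let $\varphi:C\dra Y_{\fc}$ be nonconstant, with $g_C\le1.$ If $\varphi$ is not ordinary, its image lies in the complement of the ordinary locus. Otherwise, write $\varphi=\Phi\circ\varphi_0$ as in \ref{descent}. By \ref{height}, the image of $\varphi_0$ lies in $Z_{\fc'},$ so the image of $\varphi$ lies in $\Phi(Z_{\fc'}).$ This is a proper closed subset since $\Phi$ is finite, and there are only countably many $\Phi.$

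A uniruled variety remains uniruled over any larger algebraically closed field, and has a dense open subset covered by rational curves. Taking $k$ uncountable, we see that $Y_{\fc}$ is not uniruled.

If $p$ is inert, then, with the identifications of \ref{partial}, we have $\fc'=\fc$ and $\Phi$ is a power of $\Fr.$ Since $Z_{\fc}$ is defined over a finite field, it has finitely many images under these powers.
\end{proof}

\begin{remark}\label{split}
The last assertion of \ref{smallgenus} is false if $g=2$ and $p=\fp\fp'$ splits. Indeed, $E\mapsto E\otimes\Ox$ maps the $j$-line to a rational curve on some $Y_{\fc},$ on which the two line bundles $\omega_{\tau}$ have the same positive degree. If $r$ is a multiple of the narrow class number, the image of this curve by $\Fr_{\fp}^r$ is again a rational curve on $Y_{\fc}.$ By \ref{partial}, the ratio of the two degrees on it is $p^r.$ These curves are thus pairwise distinct.
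\end{remark}

\section{Fields of large discriminant}\label{secnum}

\begin{lemma}\label{estimates}
There exists an effectively computable absolute constant $c_1$ such that
$$\kappa\le2^gD^{1/4},\qquad\varepsilon\le c_1^gD^{5/4}.$$
\end{lemma}

\begin{proof}
By (\cite{Louboutin} Theorem 1),
$$\kappa\le\left(\frac{\exp(1)\log D}{2(g-1)}\right)^{g-1}.$$
The first inequality follows by applying $\exp(1)x\le\exp(x)$ to $x=\log D/(4(g-1)).$

The trace of a noncentral element of finite order of $\Gamma=\op{SL}(\Ox\oplus\fb)$ is $t=\xi+\xi^{-1},$ where $\xi\ne\pm1$ is a root of unity of degree at most $2g.$ The order of $\xi$ is at most $8g^2,$ so there are at most $64g^4$ values of $t.$ We fix one of them and set $L=F(\xi).$

The elements of $\Gamma$ of trace $t,$ up to conjugation by $\op{GL}(\Ox\oplus\fb),$ inject into the set of isomorphism classes of $\Ox[\xi]$-lattices $\Lambda\subset L.$ Each of these conjugacy classes splits into at most $[\Ox^{\times}:\Ox^{\times2}]=2^g$ classes under $\Gamma.$ After scaling $\Lambda,$ we may suppose that $\fa=\Ox_L\Lambda$ belongs to a fixed set of representatives of the $h_L$ ideal classes of $L.$ Set $\delta=\xi-\xi^{-1}.$ Since $\delta\Ox_L\subset\Ox[\xi],$ we have $\delta\fa\subset\Lambda\subset\fa.$ The module $\fa/\delta\fa$ has $\Nm(4-t^2)\le4^g$ elements and each of its $\Ox$-submodules is generated by two elements. So there are at most $16^g$ possibilities for $\Lambda,$ and at most $32^gh_L$ conjugacy classes of trace $t$ in $\Gamma.$

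Finally, the absolute value $D_L$ of the discriminant of $L$ is at most $4^gD^2.$ By Minkowski's bound, each ideal class of $L$ contains an integral ideal of norm at most $D_L^{1/2}.$ Hence
$$h_L\le D_L^{5/8}\zeta_L(5/4)\le4^{5g/8}\zeta(5/4)^{2g}D^{5/4},$$
which gives the second inequality.
\end{proof}

\begin{lemma}\label{quadratic}
If $g=2$ and $D\ge2\cdot10^7,$ then $(H_{\mu})$ holds for $\mu=101/100.$
\end{lemma}

\begin{proof}
We use the classical bound $L(1,\chi)\le\log\Delta$ for a primitive quadratic character $\chi$ of conductor $\Delta>4.$ It gives $\kappa\le\log D,$ and it bounds the class number of the imaginary quadratic field of discriminant $-\Delta$ by $\sqrt{\Delta}\log\Delta/\pi.$

Write $F=\Q(\sqrt{d}),$ with $d$ squarefree. Since $D>12,$ every elliptic point has order $2$ or $3.$ Let $s_2$ and $s_3$ be their numbers, which do not depend on $\fc,$ so that $\varepsilon=s_2+2s_3.$ They are given by Prestel's formulas (\cite{Prestel}, \cite{vdG} I.5). The number $s_2$ is the class number of $\Q(\sqrt{-d})$ multiplied by $1$ if $d\equiv1,$ by $3$ if $d\equiv2,$ and by $4$ or $10$ if $d\equiv3$ modulo $4.$ The number $s_3$ is the class number of $\Q(\sqrt{-3d})$ multiplied by $1$ if $3\nmid d,$ and by $3$ or $5$ otherwise. In these five cases, $\Delta$ is respectively equal to $4D,$ $D,$ $D/4,$ $3D$ and $D/3.$ It follows that
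$$s_2\le2\sqrt{D}\log D,\qquad s_3\le\sqrt{D}\log D,\qquad\varepsilon\le4\sqrt{D}\log D.$$

Since $\zeta_F(2)\ge\zeta(4)=\pi^4/90,$ the left side of $(H_{\mu})$ is at least $D^{3/2}/720.$ The right side is at most
$$D^{3/2}\left(0.26\,\frac{\log D}{\sqrt{D}}+247\,\frac{\log D}{D}\right).$$
The expression in parentheses is decreasing for $D\ge2\cdot10^7,$ and it is less than $0.0012<1/720$ at $D=2\cdot10^7.$
\end{proof}

\begin{theorem}\label{main}
There exists an effectively computable absolute constant $c$ with the following property. Suppose that $D\ge c^g,$ or that $g=2$ and $D\ge2\cdot10^7.$ Then, for every prime $p\nmid D$ and every $\fc,$ the variety $Y_{\fc}$ is not uniruled. If, in addition, $p$ is inert in $F,$ the curves of geometric genus at most $1$ of $Y_{\fc}$ are contained in a proper closed subset.
\end{theorem}

\begin{proof}
By \ref{smallgenus}, it is sufficient to check $(H_{\mu})$ for some rational number $\mu>g/2.$ The quadratic case is \ref{quadratic}. In general, we take $\mu=g.$ Since $g^g/g!\le3^g,$ lemma \ref{estimates} bounds the right side of $(H_g)$ by $(2+33c_1)^gD^{5/4}.$ The left side is greater than $(4\pi^2)^{-g}D^{3/2}.$ So $(H_g)$ holds if $D\ge c^g,$ where $c=\left(4\pi^2(2+33c_1)\right)^4.$
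\end{proof}

\end{document}
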